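\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\id}{{\rm id}}
\newcommand{\dist}{{\rm dist}}

\begin{document}

\baselineskip=14pt

\title[Global linearization of commuting diffeomorphisms]
{Coboundaries and global linearization \\ of commuting diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37C85, 37C15, 37C55. Secondary: 37A20, 37E45, 11J83, 51F30}
\keywords{commuting diffeomorphisms, $\Z^k$ actions, joint coboundaries, Denjoy's theorem,
Herman--Yoccoz theorem, Diophantine translations, asymptotic dimension}

\begin{abstract}
Let $f_1,\dots,f_k$ be commuting $C^\infty$ diffeomorphisms of the torus $\T^d$, with
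$k>d(d+5)/2$. We prove that if a continuous map conjugates, or only semi-conjugates, them to
translations which satisfy a Diophantine condition of full measure, then this map is $C^\infty$
and the $f_i$ are smoothly conjugate to translations. The $f_i$ need not be close to
translations, and nothing is assumed about the derivatives of their iterates. Thus the theorems
of Denjoy and of Herman and Yoccoz extend to every dimension for Diophantine actions of large
rank. For smooth linearization it is even enough that the ergodic averages of the displacements
converge uniformly with some power rate. The results hold on any closed connected
$d$-dimensional manifold, which then has to be the standard torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an orientation preserving $C^\infty$ diffeomorphism of the circle $\T=\R/\Z$ with
irrational rotation number $\alpha$, and write a lift of $f$ as $x+\alpha+\varphi(x)$.
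Poincar\'e's semi-conjugacy of $f$ to the rotation amounts to a continuous solution $w$ of
the equation $w-w\circ f=\varphi$; in other words, $\varphi$ is a {\it coboundary}.
Denjoy \cite{De} proved that the semi-conjugacy $x+w(x)$ is a homeomorphism. When $\alpha$ is
Diophantine it is a $C^\infty$ diffeomorphism, by the theorem of Herman \cite{He} and Yoccoz
\cite{Yo}. Unlike the earlier result of Arnold \cite{Ar}, this theorem is {\it global}:
$f$ may be far from the rotation. Commuting circle diffeomorphisms with simultaneously
Diophantine rotation numbers were linearized by Moser \cite{Mo} in the local case, and by
Fayad and Khanin \cite{FKh} in the global case.
\smallskip

The local theory extends to $\T^d$; see Herman \cite{He} and Karaliolios \cite{Ka} for one map,
and Damjanovi\'c and Fayad \cite{DF}, Petkovi\'c \cite{Pe} and Wilkinson and Xue \cite{WX} for
commuting maps. The global theory rests on distortion estimates which use the order of the
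circle, and its extension is an old problem. McSwiggen \cite{Mc} constructed
$C^{d+1-\varepsilon}$ diffeomorphisms of $\T^d$ which are semi-conjugate to minimal translations
and have wandering domains. Norton and Sullivan \cite{NS} excluded such domains on $\T^2$ under
assumptions of bounded geometry. Fayad and Krikorian \cite[Question 1]{FKr} asked whether a
topological conjugacy between a smooth diffeomorphism of $\T^d$ and a Diophantine translation
must be smooth. Closest to the present work are the results of Wilkinson and Xue \cite{WX}, who
obtained global rigidity on $\T^2$ for commuting families which are normalized by an Anosov
diffeomorphism; there the invariant foliations bring back the one-dimensional theory.
\smallskip

For commuting operators $T$ and $S$ on a space $X$, Cohen and Lin \cite{CL} compared the space
$(I-T)X\cap(I-S)X$ of {\it joint coboundaries} with the space $(I-T)(I-S)X$ of {\it double
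coboundaries}, and related both to rates of convergence of ergodic averages. They showed that
for two irrational rotations these spaces differ when $X=C(\T)$. The linearization of commuting
maps is a non-linear problem of this kind, in which the joint coboundary is produced by the
maps themselves.

Let $f_1,\dots,f_k$ be commuting diffeomorphisms of a closed connected manifold $M$. Put
$T_iu=u\circ f_i$, and $f^n=f_1^{n_1}\circ\dots\circ f_k^{n_k}$ for $n\in\Z^k$. Suppose that
$\pi:M\to\T^d$ and $\varphi_i:M\to\R^d$ are continuous, $\alpha_i\in\R^d$, and
\begin{equation}\label{setting}
\pi\circ f_i=\pi+\alpha_i+\varphi_i \mod \Z^d,\qquad i=1,\dots,k.
\end{equation}
The main example is $M=\T^d$ and $\pi=\id$; then (\ref{setting}) says that
$x+\alpha_i+\varphi_i(x)$ is a lift of $f_i$. We write $n\cdot\alpha=\sum_i n_i\alpha_i$. The
following observation is standard.

\begin{prop}\label{cocycle}
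Assume (\ref{setting}).

(i) $(I-T_j)\varphi_i=(I-T_i)\varphi_j$, so this function is a joint coboundary. Hence
there is a cocycle $\varphi:\Z^k\times M\to\R^d$ with $\varphi(e_i,\cdot)=\varphi_i$, and
$$
\varphi(n+n',x)=\varphi(n,x)+\varphi(n',f^nx),\qquad
\pi(f^nx)=\pi(x)+n\cdot\alpha+\varphi(n,x) \mod\Z^d.
$$

(ii) If $\varphi_i=(I-T_i)w$ for every $i$, then the function in (i) is the double coboundary
$(I-T_i)(I-T_j)w$, and $(\pi+w)\circ f_i=(\pi+w)+\alpha_i$.
\end{prop}
\begin{proof}
Computing $\pi\circ f_i\circ f_j$ in two ways, we see that the continuous function
$(I-T_j)\varphi_i-(I-T_i)\varphi_j$ takes values in $\Z^d$, so it is constant. Its integral with
respect to a common invariant probability is zero, which gives (i). Part (ii) follows by
substitution.
\end{proof}

The size of the ergodic sums of the $\varphi_i$ is measured by
$$
D(n):=\max_{1\le i\le k}\Big\|\sum_{j=0}^{n-1}T_i^j\varphi_i\Big\|_{C(M)} .
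$$
In the main example, $D(n)=o(n)$ means that all the orbits of $f_i$ have the rotation vector
$\alpha_i$. In the situation of (ii) the sequence $D(n)$ is bounded. Our main result is that
when $k$ is large, any power saving in $D(n)$ forces the situation of (ii), with $w$ smooth.
The arithmetic assumption, defined in Section 2, holds for Lebesgue almost every
$(\alpha_1,\dots,\alpha_k)$.

\begin{theo}\label{torus}
Let $k>d(d+5)/2$, and let $(\alpha_1,\dots,\alpha_k)\in(\R^d)^k$ be totally Diophantine.
Let $f_1,\dots,f_k$ be commuting $C^\infty$ diffeomorphisms of $\T^d$, with lifts
$x+\alpha_i+\varphi_i(x)$, where the $\varphi_i$ are periodic. Then the following are equivalent:

(i) For some $\sigma>0$ we have $D(n)\le n^{1-\sigma}$ for infinitely many $n$.

(ii) There is a continuous map $\pi:\T^d\to\T^d$, homotopic to the identity, with
$\pi\circ f_i=\pi+\alpha_i$ for every $i$, and $D(n)=o(n)$.

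(iii) There is a $C^\infty$ diffeomorphism $x+w(x)$ of $\T^d$ with $\varphi_i=(I-T_i)w$ for every
$i$; it conjugates each $f_i$ to the translation by $\alpha_i$.
\end{theo}

In (ii), the condition $D(n)=o(n)$ only fixes the choice of the lifts. For example, if eight
commuting smooth diffeomorphisms of $\T^2$ are topologically conjugate, by one homeomorphism,
to eight typical translations, then that homeomorphism is smooth. So the analogue of the question
of Fayad and Krikorian has a positive answer for actions of large rank, in every dimension. We
know of no earlier global linearization theorem for $d\ge2$ which assumes neither bounds on the
geometry of the iterates nor an additional invariant structure. Our method says nothing about a
single diffeomorphism.
\medskip

In Section 2 we define totally Diophantine translations, and show that they have full measure.
\smallskip

In Section 3 we obtain a substitute for Denjoy's distortion estimate, valid for every smooth
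action of $\Z^k$. The derivatives along an orbit define a Lipschitz map from $\Z^k$ to the space of
inner products on $\R^d$. When $k$ exceeds the dimension of that space, this map is bounded on some
large connected subsets of $\Z^k$. We deduce that $d+1$ independent elements of the action are close
to the identity on a small ball, in all the derivatives, after rescaling.
\smallskip

In Section 4 we embed these $d+1$ maps in a local action of $\R^{d+1}$, up to an error of
arbitrarily high order.
\smallskip

In Section 5 we use the bound on $D(n)$ to show that this local action has an open orbit. The
quotient of the orbit by $d$ of the maps is a torus, on which the remaining map is so close to a
Diophantine translation that the local theory applies. This yields the linearization, on any closed
connected $d$-dimensional manifold. The form of the local theorem which we need is proved in the
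Appendix.
\medskip

Throughout, $|\cdot|$ is the Euclidean norm, $B_t$ is the closed ball of radius $t$ about the origin
of $\R^d$, and $C$ denotes constants which may change from line to line.

\bigskip

\section{On totally Diophantine translations}

In this section we introduce a Diophantine condition which is inherited, with polynomial loss,
by the quotient tori of Section 5. Given $\alpha=(\alpha_1,\dots,\alpha_k)\in(\R^d)^k$, define
$\rho:\Z^{k+d}\to\R^d$ by $\rho(n,p)=n\cdot\alpha-p$, for $n\in\Z^k$ and $p\in\Z^d$.
\smallskip

{\bf Definition.} We call $\alpha$ {\it totally Diophantine} if there are $\gamma,\tau>0$ such that
\begin{equation}\label{dio}
\big|\det\big(\rho(v_1),\dots,\rho(v_d)\big)\big|\ge\gamma\big(\max_j|v_j|\big)^{-\tau}
\end{equation}
whenever $v_1,\dots,v_d\in\Z^{k+d}$ are linearly independent.
\smallskip

For $d=1$ this is the usual Diophantine condition on the vector $(\alpha_1,\dots,\alpha_k)$.

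\begin{prop}\label{full}
Lebesgue almost every $\alpha\in(\R^d)^k$ is totally Diophantine.
\end{prop}
\begin{proof}
Regard $\alpha$ as a $d\times k$ matrix, and fix independent $v_1,\dots,v_d$. By the Cauchy--Binet
formula, the determinant in (\ref{dio}) is an integer combination $P(\alpha)$, with coefficients not
all zero, of 1 and of the minors of $\alpha$ of all orders. Different minors have no monomial in
common, so $P$ is a non-zero integer polynomial of degree at most $d$. By the Remez inequality
\cite{BG}, the part of a fixed cube on which $|P|\le\delta$ has measure at most $C\delta^{1/d}$, with
$C$ independent of $P$. There are at most $CH^{d(k+d)}$ choices of $v_1,\dots,v_d$ of norm at most $H$.
Hence for $\tau$ large the Borel--Cantelli lemma shows that for almost every $\alpha$, (\ref{dio})
holds with $\gamma=1$ apart from finitely many choices. Since almost surely no $P(\alpha)$ vanishes,
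these exceptions are removed by decreasing $\gamma$.
\end{proof}

{\bf Example.} Let the $kd$ entries of $\alpha$ be square roots of distinct primes. Their square-free
monomials are linearly independent over $\mathbb Q$. So $P(\alpha)$ is a non-zero algebraic integer in a
fixed number field, with all conjugates at most $C\max_j|v_j|^d$ in absolute value. Its norm is a
non-zero integer, hence $\alpha$ is totally Diophantine.

\begin{lem}\label{inherit}
Let $\alpha$ satisfy (\ref{dio}), and put $b=\tau+d$. Let $v_0,\dots,v_d\in\Z^{k+d}$ be linearly
independent with $|v_j|\le H$, and let $W$ be the matrix with columns $\rho(v_1),\dots,\rho(v_d)$.
Then $\|W^{-1}\|\le CH^{b-1}$, and $\omega:=W^{-1}\rho(v_0)$ satisfies
$$
|q\cdot\omega-q_0|\ge C^{-1}H^{-b}(|q_0|+|q|)^{-b}\qquad\text{for }\ 0\ne(q_0,q)\in\Z\times\Z^d.
$$
Here $C$ depends only on $\alpha,\gamma,\tau$.
\end{lem}
\begin{proof}
The first estimate follows from (\ref{dio}) and $\|W\|\le CH$. Let $\Delta$ be the determinant of the
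square matrix with columns $(q_j,\rho(v_j))$, $0\le j\le d$. Subtracting from the column $0$ the
combination of the others with coefficients $\omega_j$, we get $\Delta=(q_0-q\cdot\omega)\det W$.

Choose $i$ with $q_i\ne0$. The $d$ vectors $v_j':=q_iv_j-q_jv_i$, $j\ne i$, are independent, of norm
at most $2H(|q_0|+|q|)$. The corresponding column operations show that
$|q_i|^{d-1}|\Delta|=|\det(\rho(v'_j))_{j\ne i}|$. Now apply (\ref{dio}) and $|\det W|\le CH^d$.
\end{proof}

{\bf Remark.} Taking $v_0=(e_i,0)$ and $v_j=(0,-e_j)$, we see that each $\alpha_i$ is a Diophantine
vector in the usual sense. In particular, the translation by $\alpha_i$ is minimal.

\bigskip

\section{Bounded derivatives of commuting diffeomorphisms}

In this section we show that every smooth action of $\Z^k$, with $k$ large, has many elements which are
close to the identity on a small ball. No arithmetic assumption is used.
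\smallskip

Two points of $\Z^k$ are {\it adjacent} if no coordinate of their difference exceeds 1 in absolute value,
and a {\it path} is a sequence of successively adjacent points. A metric space $Y$ has {\it asymptotic
dimension at most} $\nu$ if for every $r$ it can be covered by sets $U_0,\dots,U_\nu$, each of which is
a union of pieces of uniformly bounded diameter, with distances greater than $r$ between different
pieces. We use three known results.
\smallskip

(A) {\it If $G$ is a connected Lie group and $G_0$ is a maximal compact subgroup, then $G/G_0$ with an
invariant Riemannian metric has asymptotic dimension $\dim G/G_0$} (Carlsson and Goldfarb \cite{CG}; see
\cite[Theorem 21]{BD}).

(B) {\it If the lattice points of a cube in $\Z^k$ are covered by $k$ sets, then one of these sets contains
a path joining two opposite faces of the cube} (the Hex theorem \cite{Ga}).

(C) {\it Suppose that each event in a finite family has probability at most $p$, and is independent of the
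collection of all the events of the family except at most $J$, itself included. If $epJ\le1$, then with
positive probability none of the events occurs} (the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}).

\begin{prop}\label{level}
Let $Y$ have asymptotic dimension at most $\nu$, let $0<a<k-\nu$, and let $u:\Z^k\to Y$ be Lipschitz.
Then there is $K$ such that for every large integer $\ell$ there exist $E\subset\Z^k$ and $p\in E$ with
the following properties:

(i) $E$ has at least $\ell^a$ points.

(ii) Every point of $E$ is joined to $p$ by a path in $E$ with at most $\ell$ steps.

(iii) $u(E)$ has diameter at most $K$.
\end{prop}
\begin{proof}
Let $L>0$ bound the distance between the images of adjacent points. Take $U_0,\dots,U_\nu$ for
$r=(2k+1)L$, with pieces of diameter at most $R$. For $j=1,\dots,k$ put
$$
V_j:=\big\{q\in\Z^k:\ \dist(u(q),U_i)\notin\big((j-1)L,\,jL\big]\ \text{ for all } i\big\}.
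$$
For a given $q$ one of the $\nu+1$ distances is zero, so $q$ belongs to at least $k-\nu$ of the sets $V_j$.

Consider a path in $V_j$, and choose $i$ such that $U_i$ contains the image of its first point. In one step
the distance to $U_i$ changes by at most $L$, so it remains at most $(j-1)L$ along the whole path. Thus the
image of each point of the path is within $kL$ of a piece of $U_i$, and by the choice of $r$ this is always
the same piece. Hence the image of every connected component of $V_j$ has diameter at most $K:=R+2kL$.

Let $d_j$ be the path distance inside $V_j$, and for $p\in V_j$ put
$E_j(p,t)=\{q\in V_j:d_j(p,q)\le t\}$. Each set $E_j(p,\ell)$ satisfies (ii) and (iii). We assume that all
these sets have fewer than $\ell^a$ points, and derive a contradiction for large $\ell$.
\smallskip

Put $l=\lfloor\ell/2\rfloor$ and $\lambda=\ell^{-a'}$, where $a/(k-\nu)<a'<1$. Let $r_{j,p}$, for
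$1\le j\le k$ and $p\in V_j$, be independent random variables with values in $\{0,\dots,l\}$ and
$\mathbb P(r_{j,p}\ge t)=(1-\lambda)^t$ for $t=0,\dots,l$. Fix an enumeration of $\Z^k$. The {\it $j$-centre}
of $q\in V_j$ is the first $p\in V_j$ with $d_j(p,q)\le r_{j,p}$; it exists, since $p=q$ satisfies the
inequality. Let $Z_j$ be the set of $q\in V_j$ for which the inequality is strict at the $j$-centre.

If $q,q'\in Z_j$ are adjacent and $p$ is the $j$-centre of $q$, then $d_j(p,q')\le r_{j,p}$, so the
$j$-centre of $q'$ does not come after $p$. By symmetry the two centres coincide. Hence every path in $Z_j$
stays in a single set $E_j(p,l)$.

Fix $q\in V_j$. If $d_j(p,q)=t<l$, then conditionally on $p$ being the $j$-centre of $q$, the probability
that $q\notin Z_j$ is $\mathbb P(r_{j,p}=t\,|\,r_{j,p}\ge t)=\lambda$. The probability that the $j$-centre is
at distance $l$ is at most $(2l+1)^k(1-\lambda)^l$, which is less than $\lambda$ for large $\ell$. Hence
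$\mathbb P(q\notin Z_j)\le2\lambda$. Since different values of $j$ are independent, the event
$A_q:=\{q\notin Z_1\cup\dots\cup Z_k\}$ has probability at most $(2\lambda)^{k-\nu}$.

The event $A_q$ depends only on the variables $r_{j,p}$ with $q\in V_j$ and $p\in E_j(q,l)$. So it is
independent of the collection of all $A_{q'}$ with $q'$ outside the sets $E_j(q,\ell)$, and these sets
contain together at most $k\ell^a$ points. Since $e(2\lambda)^{k-\nu}k\ell^a\to0$, by (C) there is an
outcome for which $Z_1,\dots,Z_k$ cover the cube $\{0,\dots,2l+1\}^k$. But no path in any $Z_j$ joins
opposite faces of this cube, contradicting (B).
\end{proof}

{\bf Remark.} The random partitions are those of Linial and Saks \cite{LS}. Bernshteyn and Yu \cite{BY}
combined such partitions with the local lemma to bound the asymptotic dimension of a graph by its growth
rate, a bound due to Papasoglu \cite{Pa}. The counting of the indices $j$ follows the proof of the
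Hurewicz theorem in \cite{BDLM}.
\medskip

We fix some notation for the rest of the paper. The integer $\ell$ tends to infinity, and
$$
\varepsilon:=\frac1{12d^2},\qquad \eta:=\ell^{-\varepsilon}.
$$
We consider smooth maps $u$ between Euclidean spaces which depend on $\ell$, and whose domains contain any
given compact set once $\ell$ is large. We write $u=O(\eta^j)$ if for {\it every} $r$ and every compact set,
the $C^r$ norm of $u$ on that set is at most $C\eta^j$ for large $\ell$. Identities between such maps are meant
to hold on any given compact set for large $\ell$. By the chain rule, if $u=O(\eta^j)$, $v=O(1)$ and
$v'=v+O(\eta^i)$ with $i\ge0$, then
\begin{equation}\label{calculus}
u\circ v=O(\eta^j),\qquad u\circ v'-u\circ v=O(\eta^{i+j}).
\end{equation}
By the inverse function theorem, a map of the form $\id+O(\eta)$ has an inverse of the same form, after
restriction to a ball whose radius tends to infinity slowly enough.

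\begin{theo}\label{returns}
Let $f_1,\dots,f_k$ be commuting $C^\infty$ diffeomorphisms of a closed $d$-dimensional manifold $M$, with
$k>d(d+5)/2$. Then for every large $\ell$ there exist linearly independent vectors $m_0,\dots,m_d\in\Z^k$ with
$|m_i|\le C\ell$, and a diffeomorphism $\kappa$ of $\R^d$ onto an open subset of $M$, such that
$$
\kappa^{-1}\circ f^{m_i}\circ\kappa=\id+O(\eta),\qquad i=0,\dots,d.
$$
For each fixed $t$, the diameter of $\kappa(B_t)$ tends to zero as $\ell\to\infty$.
\end{theo}
\begin{proof}
Fix a Riemannian metric on $M$ and a point $x_0$, and put $x_n=f^nx_0$. Let $Y$ be the space of positive
definite quadratic forms on $T_{x_0}M$, with
$$
\dist(Q,Q')=\max_{v\ne0}\big|\log\big(Q(v)/Q'(v)\big)\big|.
$$
This distance is bi-Lipschitz equivalent to an invariant Riemannian metric on $GL_d^+(\R)/SO_d$, so by (A) the
asymptotic dimension of $Y$ is $\nu=d(d+1)/2$. The map $u:\Z^k\to Y$ defined by $u(n)(v)=|D_{x_0}f^nv|^2$ is
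Lipschitz, because the $f_i$ commute and $M$ is compact. By assumption $k-\nu\ge2d+1$. Take $E$ and $p$ from
Proposition \ref{level}, with $a=2d+\frac12$.

Choose finitely many charts $\kappa_\beta:\R^d\to M$ such that the sets $\kappa_\beta(B_1)$ cover $M$. For
$n\in\Z^k$ write $x_n=\kappa_{\beta(n)}(\xi_n)$ with $\xi_n\in B_1$, and put
$\kappa_{[n]}(z)=\kappa_{\beta(n)}(\xi_n+z)$. The maps
$$
\phi_{n,n'}:=\kappa_{[n']}^{-1}\circ f^{n'-n}\circ\kappa_{[n]}
$$
fix the origin. For adjacent $n,n'$ they are defined on a ball of fixed radius, and are uniformly bounded
there in every $C^r$ norm. Put $A(n)=D\phi_{p,n}(0)$. By (iii), for $n\in E$ the matrices $A(n)^{\pm1}$ are
bounded independently of $\ell$.

We sort the points $n\in E$ according to $\beta(n)$, to $\xi_n$ with precision $\ell^{-1}\eta^2$, and to
$A(n)$ with precision $\eta$. The number of classes is at most
$C\ell^{d+2d\varepsilon+d^2\varepsilon}\le C\ell^{d+1/4}$, so one class has at least $C^{-1}\ell^{d+1/4}$
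points. By (ii), $E$ lies in a cube of side $2\ell$. An affine subspace of dimension $d$ projects injectively to
some $d$ coordinates, so it contains at most $(2\ell+1)^d$ points of $E$. Therefore our class contains affinely
independent points $o,o+m_0,\dots,o+m_d$, and $|m_i|\le2\sqrt k\,\ell$.

Put $R=\eta/\ell$ and $\kappa(z)=\kappa_{[o]}(Rz)$. Fix $i$ and write $o'=o+m_i$. Since $\beta(o')=\beta(o)$,
\begin{equation}\label{rescaled}
\kappa^{-1}\circ f^{m_i}\circ\kappa(z)=R^{-1}(\xi_{o'}-\xi_o)+R^{-1}\phi_{o,o'}(Rz).
\end{equation}
The first term is $O(\eta)$. To estimate the second, join $o$ to $o'$ by a path $o_0,\dots,o_J$ in $E$ with
$J\le2\ell$. The matrices $A_j:=A(o_j)A(o)^{-1}$ and their inverses are bounded, $A_0=I$, and
$A_J=I+O(\eta)$. Put
$$
\chi_j(z):=R^{-1}A_j^{-1}\phi_{o_{j-1},o_j}(RA_{j-1}z),\qquad \Xi_j:=\chi_j\circ\dots\circ\chi_1 .
$$
Then the second term of (\ref{rescaled}) is $A_J\Xi_J(z)$.

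Fix $t$ and $r$. We have $\chi_j(0)=0$ and $D\chi_j(0)=I$, and the derivatives of $\chi_j$ of order $r'\ge2$
are at most $CR^{r'-1}$. So $\|\chi_j-\id\|_{C^r(B_{t+1})}\le CR$. As long as
$\|\Xi_{j-1}-\id\|_{C^r(B_t)}\le1$, the difference $\Xi_j-\Xi_{j-1}=(\chi_j-\id)\circ\Xi_{j-1}$ has norm at most
$CR$ in $C^r(B_t)$, with $C$ independent of $j$ and $\ell$. Since $JR\le2\eta\to0$, induction on $j$ gives
$\|\Xi_J-\id\|_{C^r(B_t)}\le2C\eta$ for large $\ell$. This proves the theorem.
\end{proof}

{\bf Remark.} On the circle, Deroin, Kleptsyn and Navas \cite{DKN} controlled distortion by choosing good paths
in $\Z^k$. For linear cocycles, Avila and Krikorian \cite{AK} showed how bounds along one orbit make
renormalization possible. Above, the paths and the bounds are both supplied by dimension theory.

\bigskip

\section{Interpolation of commuting maps close to the identity}

In this section we define the powers of the maps of Theorem \ref{returns} with real exponents. It is classical
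that a map close to the identity agrees to high order with the time one map of a flow. We use interpolation of
the iterates, as Gelfreich and Vieiro \cite{GV} did for a single map.
\smallskip

For $q=(q_0,\dots,q_d)\in\Z^{d+1}$ put $m(q)=\sum_iq_im_i$ and $g^q=\kappa^{-1}\circ f^{m(q)}\circ\kappa$. Let
$e_0,\dots,e_d$ be the standard basis of $\R^{d+1}$, and write $g_i=g^{e_i}$. For fixed $q$ and $q'$ we have
$g^q=\id+O(\eta)$ and $g^{q+q'}=g^q\circ g^{q'}$.

\begin{prop}\label{flow}
Fix an integer $N\ge1$. There is a smooth map $\Phi(s,z)$, with $s\in\R^{d+1}$ and $z\in\R^d$, such that:

(i) $\Phi(s,z)=z+O(\eta)$ and $\Phi(0,z)=z$.

(ii) $\Phi(s+e_i,z)=g_i(\Phi(s,z))$ for $i=0,\dots,d$.

(iii) $\Phi(s,\Phi(t,z))=\Phi(s+t,z)+O(\eta^N)$.

\noindent The estimates hold jointly in all the variables, with constants which may depend on $N$.
\end{prop}
\begin{proof}
Put $\nabla_iu=u\circ g_i-u$. By (\ref{calculus}), $u=O(\eta^j)$ implies $\nabla_iu=O(\eta^{j+1})$. Since
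$g^{q+e_i}-g^q=\nabla_ig^q$, the finite differences of order $j$ of the function $q\mapsto g^q$ are $O(\eta^j)$
at every fixed $q$. Consider the Newton polynomial
$$
Q(s,z):=\sum_{j_0+\dots+j_d<N}\binom{s_0}{j_0}\cdots\binom{s_d}{j_d}
\big(\nabla_0^{j_0}\cdots\nabla_d^{j_d}\,\id\big)(z).
$$
Then $Q(s,z)=z+O(\eta)$ and $Q(0,z)=z$. The differences of $q\mapsto g^q-Q(q,\cdot)$ of order less than $N$
vanish at $0$, and those of order $N$ are $O(\eta^N)$ at every fixed $q$. Summing $N$ times we obtain
\begin{equation}\label{newton}
g^q=Q(q,\cdot)+O(\eta^N)\qquad\text{for every fixed } q\in\Z^{d+1}.
\end{equation}

Since $Q(t,z)-z=O(\eta)$, Taylor's formula in the second variable shows that $Q(s,Q(t,z))-Q(s+t,z)$ differs
by $O(\eta^N)$ from a polynomial in $(s,t)$ of degree at most $N^2$, whose coefficients are functions of $z$.
By (\ref{newton}) this polynomial is $O(\eta^N)$ at every fixed integer point $(s,t)$. Its coefficients are fixed
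linear combinations of finitely many such values, so
\begin{equation}\label{law}
Q(s,Q(t,z))=Q(s+t,z)+O(\eta^N).
\end{equation}

It remains to correct $Q$ so that (ii) holds exactly. Let $\chi$ be a smooth function with compact support in
$(-1,1)^{d+1}$ and $\sum_q\chi(s-q)=1$, and define
$$
P(s,z):=\sum_{q\in\Z^{d+1}}\chi(s-q)\,Q(q-s,g^{-q}z).
$$
Then $P(0,z)=z$ and $P(s+e_i,g_iz)=P(s,z)$. By (\ref{newton}) and (\ref{law}),
$P(s,z)=Q(-s,z)+O(\eta^N)=z+O(\eta)$. Let $\Phi(s,\cdot)$ be the inverse of $P(s,\cdot)$. It satisfies (i) and
(ii). Finally,
$$
Q(s,z)=Q\big(s,P(s,\Phi(s,z))\big)=Q\big(s,Q(-s,\Phi(s,z))\big)+O(\eta^N)=\Phi(s,z)+O(\eta^N),
$$
so (iii) follows from (\ref{law}).
\end{proof}

Let $X(z):=\partial_s\Phi(0,z)$. This is a $d\times(d+1)$ matrix, and $X=O(\eta)$. Differentiating (iii)
with respect to $t$ at $t=0$ we get
\begin{equation}\label{generator}
\partial_s\Phi(s,z)=\partial_z\Phi(s,z)\,X(z)+O(\eta^N).
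\end{equation}
Since $\partial_z\Phi=I+O(\eta)$, integration along a segment gives, for $s,\theta,z$ in fixed bounded sets,
\begin{equation}\label{slow}
|\Phi(s+\theta,z)-\Phi(s,z)|\le2|X(z)\theta|+C\eta^N.
\end{equation}

\bigskip

\section{Linearization of commuting diffeomorphisms}

In this section we prove the following general form of Theorem \ref{torus}.

\begin{theo}\label{main}
Let $f_1,\dots,f_k$ be commuting $C^\infty$ diffeomorphisms of a closed connected $d$-dimensional manifold $M$,
with $k>d(d+5)/2$. Assume that (\ref{setting}) holds with $\alpha$ totally Diophantine, and that for some
$\sigma>0$ we have $D(n)\le n^{1-\sigma}$ for infinitely many $n$. Then there is a $C^\infty$ diffeomorphism
$h:\T^d\to M$ such that every $h^{-1}\circ f_i\circ h$ is a translation.
\end{theo}

We first choose the parameters. Let $b=\tau+d$ as in Lemma \ref{inherit}, and let $a$ be the integer which
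Theorem \ref{kam} of the Appendix associates with $d$ and $b$. Put
$$
b_1=b+1+\frac{b+2}\sigma,\qquad b_2=d(2b_1+2)+1,\qquad b_3=18ab_2+1,
$$
and then fix an integer $N$ with
\begin{equation}\label{choice}
\varepsilon N>4ab_3+b_2 .
\end{equation}
Let $L$ be a large integer with $D(L)\le L^{1-\sigma}$, and put $\ell=\lfloor L^{\sigma/(b+2)}\rfloor$. We take
$m_i$, $\kappa$, $g_i$, $\Phi$ and $X$ from Sections 3 and 4, for these $\ell$ and $N$. All the assertions below
hold when $L$ is large enough, and the constants $C$ do not depend on $L$.

Dividing the coordinates of $n\in\Z^k$ by $L$ with remainder, we obtain from the cocycle identity that
\begin{equation}\label{deviation}
|\varphi(n,x)|\le C\big(|n|L^{-\sigma}+L\big)\qquad\text{for all } n\in\Z^k,\ x\in M.
\end{equation}
Since this holds for infinitely many $L$, we also have
\begin{equation}\label{sublinear}
\sup_x|\varphi(n,x)|=o(|n|)\qquad\text{as } |n|\to\infty.
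\end{equation}

Let $\Pi:\R^d\to\R^d$ be a continuous lift of $\pi\circ\kappa$. Since $\kappa(B_4)$ is small, $\Pi(B_4)$ has
diameter at most 1. By Proposition \ref{cocycle}, the continuous function
$$
m_i\cdot\alpha+\varphi(m_i,\kappa z)-\Pi(g_iz)+\Pi(z),\qquad z\in B_3,
$$
takes values in $\Z^d$. So it is a constant $p_i$, and $|p_i|\le C\ell$. Put $\rho_i=\rho(m_i,p_i)$. The vectors
$(m_i,p_i)$ are linearly independent, so Lemma \ref{inherit} applies to them, in any order, with $H=C\ell$.
Define a cocycle of $\Z^{d+1}$ by
$$
c(q,x):=\sum_{i=0}^dq_i\rho_i+\varphi(m(q),x).
$$
Then $\pi(f^{m(q)}x)=\pi(x)+c(q,x)$ mod $\Z^d$. By the choice of the $p_i$ and the cocycle identity, for $q$ in
any fixed finite set we have
\begin{equation}\label{telescope}
c(q,\kappa z)=\Pi(g^qz)-\Pi(z),\qquad z\in B_2.
\end{equation}

\begin{lem}\label{escape}
If $q\in\{0\}\times\Z^d$ and $|c(q,x)|\le1$ for some $x\in M$, then $|q|\le\ell^{b_1}$.
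\end{lem}
\begin{proof}
By Lemma \ref{inherit}, $|\sum_iq_i\rho_i|\ge\ell^{-b}|q|$. Since $|m(q)|\le C\ell|q|$ and
$L^{-\sigma}\le\ell^{-b-2}$, (\ref{deviation}) yields
$$
\ell^{-b}|q|\le1+C\ell^{-b-1}|q|+CL .
$$
Hence $|q|\le C\ell^bL$. As $L\le(2\ell)^{(b+2)/\sigma}$, the lemma follows.
\end{proof}

The next lemma shows that the approximate action $\Phi$ has an open orbit.

\begin{lem}\label{open}
Put $\delta=\ell^{-2b_1-2}$. There is $z\in B_1$ such that $|X(z)\theta|\ge\delta|\theta|$ for every
$\theta\in\{0\}\times\R^d$.
\end{lem}
\begin{proof}
Assume not. We construct points $z_j\in B_1$ and vectors $S_j\in\{0\}\times\R^d$, starting with $z_0=0$ and
$S_0=0$. We always write $S_j=q^{(j)}-s_j$ with $q^{(j)}\in\{0\}\times\Z^d$ and $s_j\in\{0\}\times[0,1)^d$.

Given $z_j\in B_1$ and $S_j$, choose a unit vector $\theta_j\in\{0\}\times\R^d$ with $|X(z_j)\theta_j|<\delta$.
After changing its sign if necessary, $\theta_j\cdot S_j\ge0$. Put $S_{j+1}=S_j+\theta_j$; then
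$|S_{j+1}|^2\ge|S_j|^2+1$. Define $z_{j+1}$ by
\begin{equation}\label{step}
\Phi(s_{j+1},z_{j+1})=\Phi(s_{j+1}+\theta_j,z_j).
\end{equation}
The inverse of $\Phi(s_{j+1},\cdot)$ is 2-Lipschitz on $B_2$, and $\eta^N\le\delta$ by (\ref{choice}). So
(\ref{slow}) gives $|z_{j+1}-z_j|\le C\delta$. Consequently $z_j$ remains in $B_1$ for
$j\le J:=\lfloor\ell^{2b_1+1}\rfloor$.

The points $y_j:=\Phi(s_j,z_j)$ lie in $B_2$. The vectors $q^{(j+1)}-q^{(j)}=\theta_j+s_{j+1}-s_j$ lie in a fixed
finite set, and (\ref{step}) with Proposition \ref{flow}(ii) gives the exact relation
$$
y_{j+1}=g^{q^{(j+1)}-q^{(j)}}(y_j).
$$
Adding the equalities (\ref{telescope}) along this orbit, we get $c(q^{(J)},\kappa y_0)=\Pi(y_J)-\Pi(y_0)$, which
has norm at most 1. By Lemma \ref{escape}, $|q^{(J)}|\le\ell^{b_1}$. This contradicts
$|q^{(J)}|\ge|S_J|-\sqrt d\ge\sqrt J-\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
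{\it Step 1: a chart along the open orbit.} Fix the point $z$ of Lemma \ref{open}. Among the $d\times d$ minors
of $X(z)$, the largest in absolute value is at least $\delta^d$. Renumber $m_0,\dots,m_d$, together with all the
objects attached to them, so that this is the minor of the matrix $X'$ formed by the columns $1,\dots,d$. Since
$\|X'\|\le1$, we have $\|(X')^{-1}\|\le\delta^{-d}$. By Cramer's rule the column $0$ equals $X'\theta$ with
$\theta\in[-1,1]^d$; that is, $X(z)(1,-\theta)=0$.

For $s\in\R^d$ put $\Psi(s)=\Phi((0,s),z)$, and regard $e_1,\dots,e_d$ as the standard basis of $\R^d$. By
Proposition \ref{flow}(ii) and (\ref{slow}), for $s\in[-4,4]^d$ we have
\begin{equation}\label{psi}
g_i\Psi(s)=\Psi(s+e_i)\quad(1\le i\le d),\qquad |g_0\Psi(s)-\Psi(s+\theta)|\le C\eta^N .
\end{equation}
On the same cube $\|D^2\Psi\|\le1$. Also, (\ref{generator}) and (\ref{choice}) give
$$
\|D\Psi(s)^{-1}\|\le4\delta^{-d}\le\Lambda:=\ell^{b_2}.
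$$
Hence for $y\in[-3,3]^d$ the map $\Psi$ is injective on the ball of radius $1/(2\Lambda)$ about $y$, and the
image of this ball contains the ball of radius $1/(4\Lambda^2)$ about $\Psi(y)$. The local inverse is
$2\Lambda$-Lipschitz, and its derivatives of order $r$ are at most $C_r\Lambda^{2r-1}$.
\smallskip

{\it Step 2: a map of the quotient torus.} By (\ref{choice}), $C\eta^N<1/(4\Lambda^2)$. So for $s\in[-2,2]^d$
there is a unique point $G(s)$ within $1/(2\Lambda)$ of $s+\theta$ such that $\Psi(G(s))=g_0\Psi(s)$. The map $G$
is smooth, and
\begin{equation}\label{G}
|G(s)-s-\theta|\le C\Lambda\eta^N,\qquad \|D^rG\|\le C_r\Lambda^{2r}\quad(r\ge1).
\end{equation}
Since $g_0$ commutes with $g_i$, (\ref{psi}) and the uniqueness yield $G(s+e_i)=G(s)+e_i$. So $G$ extends to a
smooth map of $\R^d$ which commutes with the integer translations and satisfies (\ref{G}) everywhere.

By (\ref{psi}), the restriction of $\kappa\circ\Psi$ to $[-4,4]^d$ extends to a map $F:\R^d\to M$ with
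\begin{equation}\label{F}
F(s+e_i)=f^{m_i}F(s)\quad(1\le i\le d),\qquad F(G(s))=f^{m_0}F(s).
\end{equation}
Here the first relations define the extension. The last one holds on $[0,1]^d$, and therefore everywhere. The map
$F$ is a local diffeomorphism on $[0,1]^d$, hence on all of $\R^d$.
\smallskip

{\it Step 3: the rotation vector of $G$.} Let $\Theta:\R^d\to\R^d$ be the continuous lift of $\pi\circ F$ which
equals $\Pi\circ\Psi$ on $[-4,4]^d$. Then
$$
\Theta(s+e_i)-\Theta(s)=c(e_i,F(s))\quad(1\le i\le d),\qquad \Theta(G(s))-\Theta(s)=c(e_0,F(s)).
$$
Indeed, in each equation the two sides are continuous and congruent mod $\Z^d$, and they agree at $s=0$ by
(\ref{telescope}). Let $W$ be the invertible matrix with columns $\rho_1,\dots,\rho_d$. Iterating these equations,
with $\ell$ fixed, and using (\ref{sublinear}), we obtain
\begin{equation}\label{proper}
\Theta(s)=Ws+o(|s|)\quad\text{as }|s|\to\infty,\qquad \Theta(G^j(0))=j\rho_0+o(j)\quad\text{as } j\to\infty.
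\end{equation}
Since $|G^j(0)|\le Cj$, it follows that $G^j(0)/j\to\omega:=W^{-1}\rho_0$. By (\ref{G}),
$|\omega-\theta|\le C\Lambda\eta^N$. In particular $\omega$ is bounded, so Lemma \ref{inherit} gives
$$
\dist(q\cdot\omega,\Z)\ge\ell^{-b-1}|q|^{-b}\qquad\text{for }0\ne q\in\Z^d.
$$

Write $G(s)=s+\omega+u(s)$ and $K=\ell^{b_3}$. Then $K\ge\ell^{b+1}$, and by (\ref{G}) and (\ref{choice}),
$$
\|u\|_{C^{9a}}\le C\Lambda^{18a}\le K,\qquad \|u\|_{C^0}\le C\Lambda\eta^N\le K^{-4a}.
$$
We now fix $L$ so large that all the above holds and Theorem \ref{kam} applies. We get a $C^\infty$
diffeomorphism $H$ of $\R^d$ which commutes with the integer translations and satisfies $H\circ G=H+\omega$.
\smallskip

{\it Step 4: linearization of the whole action.} Put $\hat h=F\circ H^{-1}$. The space
$$
\widetilde M:=\{(x,t)\in M\times\R^d:\ \pi(x)=t\ \text{ mod }\Z^d\}
$$
is a covering space of $M$, and $(\hat h,\Theta\circ H^{-1}):\R^d\to\widetilde M$ is a local homeomorphism. It is
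proper by (\ref{proper}), so it is a covering map onto a connected component of $\widetilde M$. Therefore
$\hat h:\R^d\to M$ is the universal covering.

The group $\Gamma=\Z^d+\Z\omega$ is dense in $\R^d$. By (\ref{F}), the translation by any $t\in\Gamma$ is a lift,
through $\hat h$, of some $f^m$. Let $n\in\Z^k$, and let $\hat f$ be any lift of $f^n$. By commutativity,
$s\mapsto\hat f(s+t)-t$ is a lift of $f^n$ for every $t\in\Gamma$. A lift of $f^n$ is determined by its value
at $0$, which belongs to the discrete set $\hat h^{-1}(f^n\hat h(0))$. Hence $\hat f(s+t)=\hat f(s)+t$ for all $s$
and all small $t\in\Gamma$. By density this holds for all small $t\in\R^d$, so $\hat f$ is a translation.

The case $n=0$ shows that the deck transformations are translations, so they form a lattice in $\R^d$. After a
linear change of variables this lattice is $\Z^d$, and $\hat h$ induces the required diffeomorphism $h$.
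\end{proof}

{\bf Remark.} Write $f_i(h(x))=h(x+\beta_i)$, and let $Ax+v(x)$ be a lift of $\pi\circ h$, with $A$ an integer
matrix and $v$ periodic. By (\ref{setting}), the continuous function
$\alpha_i+\varphi_i(h(x))-A\beta_i-v(x+\beta_i)+v(x)$ is a constant vector of $\Z^d$. Averaging along an orbit and
using (\ref{sublinear}), we find that this vector is $\alpha_i-A\beta_i$. Thus
\begin{equation}\label{identify}
A\beta_i=\alpha_i\mod\Z^d,\qquad \varphi_i=(I-T_i)w\quad\text{with }\ w=-v\circ h^{-1},
\end{equation}
and $\pi+w=A\circ h^{-1}$. Since the translation by $\alpha_1$ is minimal, $A$ maps $\T^d$ onto itself, so
$\det A\ne0$.

\begin{proof}[Proof of Theorem \ref{torus}]
Clearly (iii) implies (ii). Assume (ii), and write $\pi(x)=x+w(x)$ with $w$ continuous and periodic. Then
$\varphi_i-(I-T_i)w$ is a constant vector of $\Z^d$, which is zero because $D(n)=o(n)$. So $D(n)$ is bounded, and
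(i) holds.

Assume (i), and apply Theorem \ref{main} with $M=\T^d$ and $\pi=\id$. Since $h$ is a diffeomorphism,
$A\in GL_d(\Z)$. So $\id+w=A\circ h^{-1}$ is a $C^\infty$ diffeomorphism, and (\ref{identify}) gives (iii).
\end{proof}

\begin{cor}\label{denjoy}
Let $f_1,\dots,f_k$ be commuting $C^\infty$ diffeomorphisms of a closed connected $d$-dimensional manifold $M$,
with $k>d(d+5)/2$. Let $\pi:M\to\T^d$ be continuous with $\pi\circ f_i=\pi+\alpha_i$, where $\alpha$ is totally
Diophantine. Then:

(i) $M$ is diffeomorphic to $\T^d$, and $\pi$ is a $C^\infty$ covering map. If $\pi$ is a homeomorphism, it is a
$C^\infty$ diffeomorphism.

(ii) Each $f_i$ is minimal, so it has no wandering domain, and its unique invariant probability has a positive
smooth density.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} with $\varphi_i=0$. By (\ref{identify}), $A$ maps the closed subgroup generated by
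$\beta_i$ onto $\T^d$. So this subgroup has dimension $d$ and equals $\T^d$, which proves (ii). By
(\ref{identify}) the function $w$ is invariant, hence constant. So $\pi=A\circ h^{-1}-w$ is a smooth covering map.
\end{proof}

\begin{cor}\label{rates}
Under the standing assumptions of Theorem \ref{torus}, exactly one of the following holds.

(i) $\log D(n)/\log n\to1$.

(ii) $D(n)$ is bounded, and every $C^\infty$ function which has integral zero for the unique invariant probability
belongs to $(I-T_1)\cdots(I-T_k)C^\infty(\T^d)$. In particular, every joint coboundary in $C^\infty(\T^d)$ of two
of the operators is a double coboundary in $C^\infty(\T^d)$.
\end{cor}
\begin{proof}
Since $D(n)\le Cn$, the failure of (i) is condition (i) of Theorem \ref{torus}. In that case $D(n)$ is bounded, and
we may replace the $f_i$ by the translations. Each $\alpha_i$ is Diophantine, so Fourier series show that $I-T_i$ is
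invertible on the smooth functions of integral zero.
\end{proof}

{\bf Remarks.} 1. Corollary \ref{denjoy} shows that an exotic smooth structure on $\T^d$ cannot make all the
translations by $\alpha_1,\dots,\alpha_k$ into diffeomorphisms. It also shows that no map $\pi$ as in the corollary
exists when $\dim M<d$: apply it to the maps $f_i\times\id$ on $M\times\T^{d-\dim M}$.

2. Some arithmetic assumption is needed already on the circle \cite{FKh}. Ours is stronger than the simultaneous
Diophantine condition of the local theory. A power bound on the deviations is also among the assumptions used
in \cite{WX}.

3. The rank is used only in Theorem \ref{returns}, and we do not claim that the bound $d(d+5)/2$ is optimal. For
$d=1$ it is not, since one map suffices.

4. For a single diffeomorphism of $\T^2$, a unique Diophantine rotation vector does not imply linearizability
\cite[Section 2]{FKr}. We do not know whether $D(n)=o(n)$ is sufficient in Theorem \ref{torus} when $k$ is large.

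\bigskip

\section{\sc Appendix: The local conjugacy theorem with polynomial constants}

The following theorem is a standard result of KAM theory; see \cite{He} and \cite{Ka}, whose scheme we follow. We
include the proof because Section 5 requires the smallness condition to depend polynomially on the Diophantine
constant. We write $\|\cdot\|_r$ for the $C^r$ norm of $\Z^d$-periodic maps.

\begin{theo}\label{kam}
Let $b>0$ and put $a=\lceil b\rceil+d+3$. There is $K_*=K_*(d,b)$ with the following property. Let $K\ge K_*$, and
let $G(s)=s+\omega+u(s)$ with $u\in C^\infty(\T^d,\R^d)$. Assume that $G^j(s)/j\to\omega$ for some $s$, that
$\|u\|_0\le K^{-4a}$ and $\|u\|_{9a}\le K$, and that
\begin{equation}\label{small}
\dist(q\cdot\omega,\Z)\ge K^{-1}|q|^{-b}\qquad\text{for }0\ne q\in\Z^d.
\end{equation}
Then there is a $C^\infty$ diffeomorphism $H$ of $\R^d$, with $H-\id$ periodic, such that $H\circ G=H+\omega$.
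\end{theo}
\begin{proof}
We use the interpolation inequalities $\|u\|_r\le C\|u\|_0^{1-r/r'}\|u\|_{r'}^{r/r'}$, and the tame estimates for
composition and inversion \cite[Part II]{Ha}. The latter say that when the first derivatives of the maps, and of any
inverse taken, are bounded, the $C^r$ norm of a composition or an inverse is bounded by an affine function of the
$C^r$ norms of the maps.

Put $K_0=K$, $K_{j+1}=K_j^{3/2}$ and $u_0=u$. We construct maps $G_j=\id+\omega+u_j$, conjugate to $G$, with
\begin{equation}\label{induction}
\|u_j\|_0\le K_j^{-4a},\qquad 1+\|u_j\|_{9a}\le K_j^{2a}.
\end{equation}
This holds for $j=0$. Assume it for $j$; then $\|u_j\|_1\le1$ by interpolation. Let $S_ju_j$ be the part of the Fourier
series of $u_j$ with $|q|\le K_j$, and let $\bar u_j$ be the mean of $u_j$. Let $w_j$ be the trigonometric polynomial
of mean zero with $w_j(s+\omega)-w_j(s)=\bar u_j-S_ju_j(s)$. By (\ref{small}),
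\begin{equation}\label{w}
\|w_j\|_{r+1}\le C_rK_j^{a-1}\|u_j\|_r\qquad(r\ge0).
\end{equation}
In particular $\|w_j\|_1\le K_j^{-3a}$, so $H_j:=\id+w_j$ is a diffeomorphism. Define
$G_{j+1}=H_j\circ G_j\circ H_j^{-1}$. Then
$$
u_{j+1}\circ H_j=\bar u_j+E_j,\qquad E_j:=(u_j-S_ju_j)+\big(w_j\circ G_j-w_j(\cdot+\omega)\big).
$$
The map $G_{j+1}$ has an orbit with rotation vector $\omega$, and the averages of $u_{j+1}$ along this orbit tend to
zero. Hence $|\bar u_j|\le\|E_j\|_0$, and
$$
\|u_{j+1}\|_0\le2\|E_j\|_0\le CK_j^{d-9a}\|u_j\|_{9a}+C\|w_j\|_1\|u_j\|_0\le CK_j^{d-7a}\le K_{j+1}^{-4a}.
$$
By the tame estimates and (\ref{w}), for every $r$ we have
\begin{equation}\label{high}
1+\|u_{j+1}\|_r\le C_rK_j^{a-1}(1+\|u_j\|_r).
\end{equation}
For $r=9a$ this gives the second part of (\ref{induction}) for $j+1$, provided $K_*$ is large.

By (\ref{high}), for each $r$ the sequence $K_j^{-2a}(1+\|u_j\|_r)$ is eventually decreasing, hence bounded.
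Interpolating between the norms $\|\cdot\|_0$ and $\|\cdot\|_{4r}$, we get $\|u_j\|_r\le C'_rK_j^{-2a}$, and then
$\|w_j\|_r\le C''_rK_j^{-a}$ by (\ref{w}). So $\sum_j\|w_j\|_r<\infty$ for every $r$, while $\sum_j\|w_j\|_1$ is small.
By the tame estimates, $H_j\circ\dots\circ H_0$ converges in every $C^r$ norm to a map $H$ which is $C^1$ close to the
identity, and hence is a diffeomorphism. Since $u_j\to0$, we have $H\circ G=H+\omega$.
\end{proof}

\bigskip

\end{document}
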